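# Polynomial maps from real varieties to spheres

Claude

*Autonomous unpublished manuscript*

Let $S^n\subset\mathbf R^{n+1}$ be the unit sphere. Throughout, $n\ge2$ and $q$ denotes the largest power of $2$ not exceeding $n$. The object of this note is the following criterion.

**Theorem 1.** *For an irreducible real algebraic set $X$ of dimension $d\ge1$, the following conditions are equivalent:*

(i) *some polynomial map $X\to S^n\times\dots\times S^n$ has an image of dimension $d$;*

(ii) *there are algebraically independent polynomial functions $x_1,\dots,x_d$ on $X$ such that each $1-x_j^2$ is a sum of $q$ squares of rational functions;*

(iii) *for every polynomial function $s\ne0$ on $X$, there is a nonconstant polynomial map $X\to S^n$ which is congruent to a constant modulo $s$.*

*In* (ii) *one may replace $q$ by $2q-2$.*

No condition is placed on the denominators in (ii). When $X$ is compact, (ii) therefore holds as soon as $2q-2$ is at least the Pythagoras number $p(X)$ of the function field. This is the number of squares needed to write every sum of squares in that field; it is at most $2^d$ [Pf]. Under the same bound we obtain a Weierstrass theorem, with interpolation.

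**Theorem 2.** *Let $X$ be a compact real algebraic set of dimension $d\ge1$. Assume either that $n\ge2^d$, or that $X$ is irreducible and nonsingular with $p(X)\le 2q-2$. Let $f:X\to S^n$ be a polynomial map and $Y\subset X$ an algebraic subset. Every continuous map homotopic to $f$ relative to $Y$ is a uniform limit of polynomial maps $X\to S^n$ equal to $f$ on $Y$.*

*In particular, for $n\ge 2^d$ every continuous map $X\to S^n$ is a uniform limit of polynomial maps.*

The existence problem goes back to Wood [W], who showed that polynomial maps $S^m\to S^n$ are constant for $m\ge2q$. The classical quadratic maps give the converse for $m\le47$ (see [CL]); the converse for all $m$ is the case $X=S^m$ of Theorem 1. Approximation within a homotopy class was obtained by Bochnak and Kucharz [BK] for regular maps, which may have denominators. Qian and Tang [QT] obtained it for polynomial self-maps of even-dimensional spheres.

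Section 1 contains the proof of Theorem 1, in which denominators are removed by taking commutators in an orthogonal group. In Section 2 we run the same argument at each point of $X$ and deduce Theorem 2.

## 1. Existence

Fix an even integer $m\ge2$ and put $G=SO_{m+1}$. Let $\mathcal O$ be a local $\mathbf R$-algebra whose residue field $\kappa$ is formally real. For a subalgebra $B\subset\mathcal O$ we write $B^+=B\cap\mathcal O^\times$.

For $r\in\mathcal O$, let $\Gamma(B,r)$ be the set of those $\gamma\in G(\mathcal O)$ such that the entries of $\gamma-1$ lie in $rB$ and the image of $\gamma$ in $G(\kappa)$ is not $1$. We call $B$ *flexible* if $\Gamma(B,s)\neq\varnothing$ for all $s\in B^+$. Both theorems will come from the next statement.

**Proposition 1.** *Let $A\subset\mathcal O$ be a subalgebra with $\mathcal O=(A^+)^{-1}A$. Suppose that $x_1,\dots,x_k\in A$ satisfy:*

a) *each $1-x_j^2$ is a unit of $\mathcal O$ and a sum of $m$ squares in $\mathcal O$;*

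b) *each element of $A^+$ divides in $A$ an element of $\mathbf R[x_1,\dots,x_k]^+$.*

*Then $A$ is flexible.*

We need four lemmas, in which $B$ is a subalgebra of $\mathcal O$. The first says that two matrices can cancel each other's poles. It is in the spirit of the localization method of algebraic K-theory (see [B]).

**Lemma 1.** *Let $a,b,s,t\in B^+$. If $\Gamma(B,sb^2/a)$ and $\Gamma(B,ta^2/b)$ are nonempty, so is $\Gamma(B,st)$.*

*Proof* : Take $\gamma$ in the first set and $\delta$ in the second. Let $\Omega$ be an algebraic closure of $\kappa$. As $m+1$ is odd, $G(\Omega)$ is a nonabelian simple group. The image of $\gamma$ therefore cannot commute with all conjugates of the image of $\delta$.

Now $G(\mathbf R)$ is Zariski dense in $G(\Omega)$, and conjugation by $G(\mathbf R)$ preserves each $\Gamma(B,r)$. So we may assume that $\varepsilon=\gamma\delta\gamma^{-1}\delta^{-1}$ has nontrivial image in $G(\kappa)$. We have
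$$\varepsilon-1=\big[(\gamma-1)(\delta-1)-(\delta-1)(\gamma-1)\big]\,\gamma^{-1}\delta^{-1}.$$
The bracket has entries in $stab\,B$. The inverse of an orthogonal matrix is its transpose, so $\gamma^{-1}$ has entries in $a^{-1}B$ and $\delta^{-1}$ in $b^{-1}B$. Hence $\varepsilon\in\Gamma(B,st)$. ∎

Call $P\in\mathbf R[T]$ *positive* if $P>0$ on $\mathbf R$. Up to a constant, such a $P$ is a product of polynomials $\lambda^2+(T-\mu)^2$ with $\lambda\neq0$. Since $\kappa$ is formally real, $P(x)\in\mathcal O^\times$ for every $x\in\mathcal O$.

The second lemma uses a variant of the one-variable identities of [T] and [QT, §2]. The essential point is that its denominator $c$ does not depend on $P$.

**Lemma 2.** *Let $x\in B$ and $w\in\mathcal O^m$ satisfy $|w|^2=1-x^2\in\mathcal O^\times$. Let $c\in B^+$ be such that $cw\in B^m$. Then for every positive $P$,*
$$\Gamma\big(B,\,(1-x)P(x)/c^2\big)\ne\varnothing .$$

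*Proof* : We may assume $P(-1)=1$. For an integer $L\ge1$ put
$$\varphi=\Big(\frac{1-T}2\Big)^{2L+1}P^2 .$$
The function $(1-T)P'/P$ is bounded on $\mathbf R$. So for large $L$ we have $\varphi'<0$ on $(-\infty,1)$. Moreover $\varphi(-1)=1$, and $\varphi\le0$ on $[1,\infty)$. It follows that $1-\varphi=\frac12(1+T)R$ with $R$ positive.

Write $R=\rho\bar\rho$ with $\rho\in\mathbf C[T]$, and define real polynomials $h,Q_1,Q_2$ by
$$h=1-2\varphi,\qquad Q_1+iQ_2=\Big(\frac{1-T}2\Big)^{L}P\rho .$$
Then
$$1-h^2=4\varphi(1-\varphi)=(1-T^2)(Q_1^2+Q_2^2).$$

Let $J$ be an orthogonal complex structure on $\mathbf R^m$, and set $w'=Q_1(x)w+Q_2(x)Jw$. Then $|w'|^2=1-h(x)^2$, and this is a unit of $\mathcal O$. Thus $v=(h(x),w')$ is a unit vector of $\mathcal O^{m+1}$, and its image in $\kappa^{m+1}$ is not proportional to $e=(1,0,\dots,0)$.

For a unit vector $u$, let $\sigma_u=1-2u\,{}^tu$ be the corresponding reflection. The rotation $\gamma=\sigma_v\sigma_e$ has nontrivial image in $G(\kappa)$. Up to a factor $\pm2$, the entries of $\gamma-1=(\sigma_v-\sigma_e)\sigma_e$ are $1-h(x)^2$, the $h(x)w'_j$ and the $w'_jw'_l$. They all lie in $(1-x)P(x)c^{-2}B$. ∎

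For $x\in B$, let $B_x\subset\mathcal O$ be the ring obtained from $B$ by inverting $P(x)$ for all positive $P$.

**Lemma 3.** *Assume that $\mathcal O=(B^+)^{-1}B$. Let $x\in B$ be such that $1-x^2$ is a unit and a sum of $m$ squares in $\mathcal O$. If $B_x$ is flexible, so is $B$.*

*Proof* : Choose $w$ and $c$ as in Lemma 2, and let $s\in B^+$. An element of $\Gamma(B_x,sc^4)$ belongs to $\Gamma(B,sc^4/P(x))$ for some positive $P$. By Lemma 2 applied to $P^2$, the set $\Gamma(B,P(x)^2/c^2)$ is nonempty. Lemma 1, with $a=c^2$ and $b=P(x)$, gives $\Gamma(B,s)\ne\varnothing$. ∎

It remains to pass from polynomials in one variable to polynomials in several. As in von Staudt's construction of coordinates, we recover addition from the geometry, here that of the Riemann sphere.

**Lemma 4.** *Let $x_1,\dots,x_k\in B$ be such that $P(x_j)$ is invertible in $B$ for all $j$ and all positive $P$. Then $\Gamma(B,s)\ne\varnothing$ for every $s\in\mathbf R[x_1,\dots,x_k]^+$.*

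*Proof* : Let $\Sigma$ be the set of $s\in B^+$ with $\Gamma(B,s)\ne\varnothing$. It contains $1$, and it contains every divisor of each of its elements. It is multiplicative by Lemma 1 with $a=b=1$. Put $B'=\Sigma^{-1}B\subset\mathcal O$. We claim:

$(*)$ *If $r\in B'^+$ and $\Gamma(B',r)\ne\varnothing$, then $r$ is invertible in $B'$.*

Indeed, after multiplying by an element of $\Sigma$ we may assume $r\in B^+$. Then $\Gamma(B,r/b)\neq\varnothing$ for some $b\in\Sigma$. Since $b^2\in\Sigma$, Lemma 1 with $a=1$ gives $r\in\Sigma$.

Let $D$ be the set of $t\in B'$ such that $P(t)$ is invertible in $B'$ for all positive $P$. It contains the $x_j$. If it contains $t$, it contains $\mathbf R[t]$.

We show that $D$ is stable under addition. For $t,t'\in D$, consider the elements
$$\alpha=t+t'+i,\qquad\beta=1-t'(t+i)$$
of $B'\otimes_{\mathbf R}\mathbf C$. Their norms $|\alpha|^2=1+(t+t')^2$ and $|\beta|^2=(1-tt')^2+t'^2$ are units of $\mathcal O$, because $\kappa$ is formally real. The sum of these norms is
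$$\nu=(2+t^2)(1+t'^2),$$
which is invertible in $B'$. Put
$$x=1-2|\alpha|^2/\nu,\qquad w=2\alpha\beta/\nu,$$
and view $w$ as a vector of $B'^2\subset B'^m$. Then $|w|^2=1-x^2\in\mathcal O^\times$. Lemma 2 for $B'$, with $c=P=1$, shows that $\Gamma(B',1-x)\ne\varnothing$. By $(*)$ the element $1-x$ is invertible in $B'$, hence so is $1+(t+t')^2$.

Applying this to $(t-\mu)/\lambda$ and $t'/\lambda$, we find that every $\lambda^2+(t+t'-\mu)^2$ with $\lambda\ne0$ is invertible in $B'$. So $t+t'\in D$. Since $2tt'=(t+t')^2-t^2-t'^2$, the set $D$ is a subalgebra. It therefore contains $\mathbf R[x_1,\dots,x_k]$.

Finally let $s\in\mathbf R[x_1,\dots,x_k]^+$. Then $1+s^2$ is invertible in $B'$, and the plane rotation
$$\frac1{1+s^2}\begin{pmatrix}1-s^2&-2s\\ 2s&1-s^2\end{pmatrix},$$
extended by the identity, lies in $\Gamma(B',s)$. By $(*)$, $s$ divides an element of $\Sigma$ in $B$. Hence $s\in\Sigma$. ∎

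*Proof of Proposition 1* : Let $B=(\cdots(A_{x_1})\cdots)_{x_k}$. Every element of $B^+$ is the product of a unit of $B$ and an element of $A^+$. By b) and Lemma 4, $B$ is flexible. Applying Lemma 3 $k$ times shows that $A$ is flexible. ∎

*Proof of Theorem 1* : Let $A$ be the ring of polynomial functions on $X$ and $K$ its field of fractions, which is formally real. Condition (i) means that $d$ of the coordinates of polynomial maps $X\to S^n$ are algebraically independent. We shall use twice the following observation: a nonzero element of $A$ which is algebraic over a subring $A_0$ divides a nonzero element of $A_0$.

(i) ⇒ (ii). Let $f:X\to S^n$ be polynomial, and let $E\subset\mathbf R^{n+1}$ be a subspace of dimension $q$. Denote by $f'$ and $f''$ the projections of $f$ to $E$ and $E^\perp$, and put $x_E=|f'|^2-|f''|^2$. Then
$$1-x_E^2=4|f'|^2|f''|^2 .$$
Both factors are sums of $q$ squares, since $n+1\le2q$. As $q$ is a power of $2$, sums of $q$ squares in a field are stable under multiplication [Pf]. So $1-x_E^2$ is a sum of $q$ squares in $K$.

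The traceless quadratic forms make up an irreducible representation of $O(n+1)$. Hence the $x_E$ and the constants span all the products $f_jf_l$, and the coordinates of $f$ are algebraic over the $x_E$. Letting $f$ vary, we can extract a transcendence basis of $K$ from the functions $x_E$.

(ii) ⇒ (iii). Proposition 1 applies with $\mathcal O=K$ and $m=q$; condition b) follows from the observation above. Replacing $s$ by a nonzero multiple, we may assume that it vanishes at a point of $X$. Take $\gamma\in\Gamma(A,s)$ and $e\in S^q$ with $\gamma e\ne e$. The polynomial map $\gamma e:X\to S^q\subset S^n$ is congruent to $e$ modulo $s$. It takes the value $e$ but is not identically $e$, so it is not constant.

(iii) ⇒ (i). Let $A_0$ be the algebra generated by a maximal algebraically independent set of coordinates of polynomial maps $X\to S^n$. Suppose this set has fewer than $d$ elements. By the Nullstellensatz, $(A_0\smallsetminus0)^{-1}A$ is not a field. So some $s\neq0$ in $A$ divides no nonzero element of $A_0$. But (iii) provides a nonzero multiple of $s$ which is algebraic over $A_0$, contradicting the observation.

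Finally, suppose that (ii) holds with $2q-2$ squares. Proposition 1 with $m=2q-2$ gives (iii) for the sphere $S^{2q-2}$. Since $q\le 2q-2<2q$, the implications just proved give (ii) with $q$ squares. ∎

**Corollary.** *Conditions* (i) *and* (iii) *depend on $n$ only through $q$. In particular, there is a nonconstant polynomial map $S^m\to S^q$ whenever $q\le m<2q$.*

Indeed, the identity of $S^m$ gives (i) for $X=S^m$ and $n=m$. ∎

*Remark.* By Wood's theorem, $X=S^{2q}$ does not satisfy (i). Yet $1-x^2$ is a sum of $2q$ squares for each coordinate $x$ on this sphere. So $2q-2$ cannot be replaced by $2q$ in Theorem 1.

## 2. Approximation

Let $X$ be as in Theorem 2, and let $A$ be its ring of polynomial functions. To apply Proposition 1 at a point we use two known results.

- (Mahé [M]) In a semilocal $\mathbf R$-algebra of transcendence degree at most $d$, every totally positive unit is a sum of $2^d$ squares.
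- (Panin [Pa]) Let $\mathcal O$ be a regular local ring containing $\mathbf Q$. A quadratic space over $\mathcal O$ which is isotropic over the field of fractions has a unimodular isotropic vector.

**Proposition 2.** *Let $z\in X$ and $s\in A$ with $s(z)\neq0$. There is a polynomial map $\gamma:X\to SO(n+1)$ such that $\gamma=1$ on the zero set of $s$ and $\gamma(z)$ is not a scalar matrix.*

*Proof* : Let $\mathcal O$ be the local ring of $X$ at $z$, and put $m=2q-2$. Since $X$ is compact, $A$ has generators $x_1,\dots,x_k$ with $|x_j|<1$ on $X$. By the Artin–Lang theorem, each $a=1-x_j^2$ is a totally positive unit of $\mathcal O$.

We check that $a$ is a sum of $m$ squares in $\mathcal O$. If $n\ge2^d$, then $m\ge q\ge 2^d$ and Mahé's theorem applies. In the other case, $a$ is a sum of $m$ squares in the function field. Panin's theorem gives a unimodular vector $(w,c)\in\mathcal O^m\oplus\mathcal O$ with $|w|^2=ac^2$. Here $c$ is a unit, since $c(z)=0$ would force $w(z)=0$. So $a=|w/c|^2$.

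By Proposition 1, the image $A'$ of $A$ in $\mathcal O$ is flexible. The kernel $N$ of $A\to A'$ is killed by some $t\in A$ with $t(z)\ne0$. As $A$ is reduced, $tA\cap N=0$. Lift an element of $\Gamma(A',st)$ to a matrix $\delta\equiv1\pmod{st}$ over $A$. The entries of ${}^t\delta\,\delta-1$ lie in $tA\cap N$, and so does $\det\delta-1$. Hence $\delta$ is a polynomial map $X\to SO(m+1)$, with $\delta(z)\ne1$.

It remains to lower the size of the matrix. Since $m+1$ is odd, $\delta(z)$ is not scalar. Choose $e\in S^m$ such that the angle $\theta$ between $e$ and $\delta(z)e$ lies in $(0,\pi)$. The Corollary gives a nonconstant polynomial map $\Phi:S^m\to S^q$. As $S^m$ is connected, the map $\Psi=\sigma_\Phi:S^m\to O(q+1)$ is also nonconstant.

Any two points of $S^m$ are joined by a chain of points at consecutive angles $\theta$. So $\Psi$ takes distinct values at some pair of points at angle $\theta$. Composing with an isometry of $S^m$, we may assume $\Psi(\delta(z)e)\ne\Psi(e)$. Put
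$$\gamma=\Psi(\delta e)\,\Psi(e):X\longrightarrow SO(q+1)\subset SO(n+1).$$
Then $\gamma=1$ where $s=0$. The matrix $\gamma(z)$ differs from $1$ and has $1$ as an eigenvalue, so it is not scalar. ∎

We pass to approximation through a Lie algebra, as is done for loops in [PS, 3.5.3] and for even spheres in [QT, §5].

*Proof of Theorem 2* : Consider the group of polynomial maps $X\to SO(n+1)$ equal to $1$ on $Y$, and let $H$ be its closure for uniform convergence. Let $\mathfrak h$ be the set of continuous maps $\xi:X\to\mathfrak{so}(n+1)$ such that $\exp(t\xi)\in H$ for all real $t$. By the Trotter product and commutator formulas, $\mathfrak h$ is a closed Lie algebra. It is stable under conjugation by $O(n+1)$, and its elements vanish on $Y$.

Let $E_{jk}$ be the standard generators of $\mathfrak{so}(n+1)$. Let $\mathfrak a$ be the space of continuous functions $a$ on $X$ such that $aE_{jk}\in\mathfrak h$ for all $j\ne k$. For distinct indices we have $[aE_{jk},bE_{kl}]=abE_{jl}$. As $n\ge2$, it follows that $\mathfrak a$ is a closed algebra.

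Every entry of an element $\xi$ of $\mathfrak h$ lies in $\mathfrak a$. Indeed, $\xi_{jk}E_{jk}$ is the average of $\epsilon_j\epsilon_k\,\epsilon\xi\epsilon$ over the matrices $\epsilon=\operatorname{diag}(\pm1,\dots,\pm1)$, and we can then permute the indices.

Let $z\in X\smallsetminus Y$ and $z'\in X\smallsetminus\{z\}$. Proposition 2 gives a polynomial map $\gamma$ equal to $1$ on $Y\cup\{z'\}$, with $\gamma(z)$ not scalar. Choose $E\in\mathfrak{so}(n+1)$ which does not commute with $\gamma(z)$. The curve
$$c(t)=\gamma\exp(tE)\,\gamma^{-1}\exp(-tE)$$
lies in $H$, and its derivative at $0$ is $\xi=\gamma E\gamma^{-1}-E$. Since $c(t/k)^k$ tends uniformly to $\exp(t\xi)$, we have $\xi\in\mathfrak h$. One of the entries of $\xi$ is nonzero at $z$ and zero at $z'$.

By the Stone–Weierstrass theorem, $\mathfrak a$ consists of all continuous functions vanishing on $Y$. Thus $\exp\xi\in H$ for every continuous $\xi:X\to\mathfrak{so}(n+1)$ vanishing on $Y$.

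Now let $g$ be homotopic to $f$ relative to $Y$. Subdividing the homotopy gives maps $f=g_0,g_1,\dots,g_r=g$, all equal on $Y$, such that the angle $\theta_j$ between $g_{j-1}$ and $g_j$ is everywhere less than $\pi$. Then $g_j=\exp(\xi_j)\,g_{j-1}$, where
$$\xi_j=\frac{\theta_j}{\sin\theta_j}\,\big(g_j\,{}^tg_{j-1}-g_{j-1}\,{}^tg_j\big)$$
is continuous and vanishes on $Y$. Hence $g\in Hf$, which is the first assertion.

If $n\ge2^d$, then $n>d$. Since $X$ is a polyhedron of dimension $d$, every continuous map $X\to S^n$ is homotopic to a constant. The second assertion follows by taking $Y=\varnothing$. ∎

*Remark.* The proof gives the same statement when $S^n$ is replaced by $SO(n+1)$, or by a Stiefel or Grassmann manifold of $\mathbf R^{n+1}$ in its usual matrix model.

We do not claim that $2^d$ is the best bound in Theorem 2. For nonsingular $X$, the theorem applies directly with any better estimate of the Pythagoras number. When $n\le d$ there remains the question of which nontrivial homotopy classes contain a polynomial map, and our method does not answer it.
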